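# INVARIANT DETERMINANTAL FIELDS ON COUNTABLE GROUPS ARE BERNOULLI

Claude

*Autonomous unpublished manuscript*

We prove that every nonconstant determinantal field with an equivariant Hermitian kernel on a countably infinite group is isomorphic to a Bernoulli shift. This was known for amenable groups. No assumption is made on the decay or the spectrum of the kernel, and the group need not be sofic. The proof is based on a sequential sampler that adapts on what it has discarded. Part of the field is recoded as noise that is independent of the part kept, and this noise steers the later steps. On sofic groups it follows that entropy classifies these fields up to isomorphism.

*AMS subject classifications.* Primary 37A35; secondary 60G55, 60G60, 65C05.

*Key words and phrases.* Adaption, Bernoulli shift, determinantal process, nonamenable group, rejection sampling.

**1. Introduction.** Suppose a stationary random field $X$ on a countable group $G$ is to be coded by independent variables, in a way that commutes with translations and loses no information. If this can be done, $X$ is called Bernoulli. If we only require that $X$ can be computed from the independent variables, it is called a factor of i.i.d. For free actions of amenable groups the two properties are equivalent; see Ornstein and Weiss (1987). For nonamenable groups they are not; see Popa (2006). Ornstein's criteria are then unavailable, and few natural fields have been shown to be Bernoulli; see Bowen (2020) and Lind and Schmidt (2022).

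Determinantal fields are a natural test case, since every equivariant positive contraction defines one. Lyons and Steif (2003) proved that they are Bernoulli on $\mathbb Z^d$. Lyons and Thom (2016) proved that on finitely generated sofic groups they are $\bar d$-limits of finitely dependent fields. This gives the Bernoulli property in the amenable case, and they left the nonamenable case open even for factors of i.i.d. Mészáros (2020) computed the sofic entropy. As far as we know, the factor property has been announced in a 2026 preprint by OpenAI on the free spanning forest. We have not consulted that preprint and claim no priority for the factor property. The result of this paper is the isomorphism, for all kernels and all countably infinite groups.

The idea of reusing what is discarded appears in the adaptive independent Metropolis–Hastings algorithm of Holden, Hauge and Holden (2009). That algorithm stores each discarded state in a history. Its invariance proof shows that the discarded state is independent of the state that is kept, and the history may therefore steer all later steps without bias. Our construction is similar in spirit, but is lossless and has infinitely many simultaneous updates. The discarded part of the field is turned into independent noise, which then chooses the order of the remaining updates and pays for the randomness they need. The main difficulty is that an isomorphism has no outside noise with which to start, and that a general determinantal field has no Markov property that could supply it.

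Several ideas are borrowed. Sequential sampling of invariant fields is used by Häggström, Jonasson and Lyons (2002), and the imputation of the driving variables goes back to Rosenblatt (1952). Noisy observations are used to construct factors by Nam, Sly and Zhang (2022). Markers are due to Keane and Smorodinsky (1979). Recoding along lines defined by a common factor is the method of Bowen (2012) and Seward (2022). We also use the hashing argument of Impagliazzo, Levin and Luby (1989).

**2. Definition of the field and the sampler.** Let $G$ be a countably infinite group with identity $e$, acting from the left on the set of sites $G\times[k]$, where $[k]=\{1,\dots,k\}$. A family of random bits $X_u$ is *determinantal* if there is a self-adjoint operator $0\le K\le 1$ on $\ell^2$ of its index set such that
$$P(X_u=1\text{ for all }u\in A)=\det (K_{uw})_{u,w\in A}$$
for all finite $A$. An *invariant determinantal field* is indexed by $G\times[k]$ and has a kernel $Q$ that commutes with $G$.

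All fields below are equivariant functions on a standard probability space with a measure-preserving $G$-action. Factors are identified with invariant $\sigma$-fields, modulo null sets. Let $B(s)$ be an i.i.d. field with entropy $s<\infty$ per coordinate. By Seward (2022) its isomorphism class depends only on $s$, so $B(s)\times B(t)\cong B(s+t)$.

We call $\mathcal A'$ a *Bernoulli extension* of $\mathcal A$ with entropy $s$ if it is generated by $\mathcal A$ and an independent copy of $B(s)$. An increasing union of successive Bernoulli extensions is a Bernoulli extension, and the entropies add. An isomorphism is *over* $\mathcal A$ if it is the identity on $\mathcal A$.

We need a relative setting. A *determinantal extension* consists of:

- an ergodic factor $\mathcal Z$;
- an equivariant, $\mathcal Z$-measurable family of disjoint *blocks* of sites $A_g$, $g\in G$, of size at most $m$ and possibly empty;
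- bits on these sites whose conditional law $\nu$ given $\mathcal Z$ is determinantal.

Let $\xi_g\in\{0,1\}^m$ be the contents of $A_g$, listed in an equivariant order and padded with zeros.

To sample from a probability vector $p$ on a finite set, take independent uniform proposals $z_i$ with independent uniform marks $u_i\in[0,1]$, and return the first $z_i$ with $u_i\le p(z_i)$. If the same proposals are used for $p$ and $p'$, the outputs differ with probability at most $\|p-p'\|$, where the norm is the $\ell^1$ norm; see Holenstein (2009).

We use this in two steps. Fix a map $\varphi$ from $\{0,1\}^m$ to a finite set. Sample $y$ from $\varphi_*p$, and then, with new proposals, sample from $p(\cdot\mid\varphi=y)$. Let $U$ denote the two proposal sequences, $\lambda$ their law, and $\psi(p,U)$ the output. Then $\psi(p,U)$ has law $p$. Since $\sum_y \varphi_*p(y)\,\|p(\cdot\mid y)-p'(\cdot\mid y)\|\le2\|p-p'\|$,

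(1) $\qquad P\big(\psi(p,U)\ne\psi(p',U)\big)\le3\|p-p'\|.$

The map $\varphi$ may be taken constant except in the proof of Theorem 4. The sampler is attached to the field as follows:

1. Take an i.i.d. field $C$, independent of $\mathcal Z$ and $\xi$, and i.i.d. uniform labels $T_g\in[0,1]$ that are a factor of $C$. Set $\mathcal B=\mathcal Z\vee\sigma(C)$. Call $g'$ *earlier* than $g$ if $T_{g'}<T_g$.
2. Let $p_g$ be the law of $\xi_g$ given $\mathcal B$ and the earlier blocks.
3. Given $\mathcal B$ and $\xi$, draw the $U_g$ independently from $\lambda$ conditioned on $\psi(p_g,U_g)=\xi_g$.

One may always take $C=T$. If $G$ is nonamenable, $C$ may have arbitrarily small entropy, because every nontrivial Bernoulli shift over $G$ factors onto every other; see Bowen (2019). Put
$$h=-E\log p_e(\xi_e).$$

A *local run* is a field satisfying $\xi'_g=\psi(q_g,U_g)$, where $q_g$ is determined by $\mathcal B$ and the values $\xi'_{g'}$ at earlier $g'\in gW$, for a fixed finite $W\subset G$. Call $g,g_1,\dots,g_j$ a chain if each term is earlier than the preceding one and differs from it by right multiplication by an element of $W$. The expected number of chains of length $j$ from $g$ is at most $|W|^j/(j+1)!$. Hence the maximal length, the *depth* of $g$, is finite, and a local run is computed by recursion on the depth.

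A *history* is a factor $\mathcal H\supset\mathcal B$ given which the $U_g$ are independent, each with law $\lambda(\cdot\mid E_g)$ for an $\mathcal H$-measurable set $E_g$ of positive measure. Its *information* is $i(\mathcal H)=-E\log\lambda(E_e)$.

**3. Isomorphism.** The first theorem concerns histories. Whatever is read from the proposals, in a way that may depend on the whole history, can be exchanged for independent noise.

THEOREM 1. (a) *The field $U$ is i.i.d. and independent of $\mathcal B$. Both $\mathcal B$ and $\mathcal B\vee\sigma(\xi)$ are histories, with information $0$ and $h$.*

(b) *Let $\mathcal H$ be a history with finite information. Let $Y_g=f_g(U_g)$, where the $f_g$ are equivariant, $\mathcal H$-measurable maps into a finite set. Then $\mathcal H'=\mathcal H\vee\sigma(Y)$ is a history. It is a Bernoulli extension of $\mathcal H$ with entropy $H(Y_e\mid\mathcal H)=i(\mathcal H')-i(\mathcal H)$.*

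The next theorem says that the sampler converges. In particular, $\xi$ is a function of $\mathcal B$ and $U$.

THEOREM 2. *There are local runs $\xi^n$ with $P(\xi^n_e\ne\xi_e)\to0$.*

The local runs can be read both with and without knowledge of $\xi$. Comparing the two readings gives an isomorphism, provided a little outside noise is available.

THEOREM 3. *Let $\mathcal H$ and $\mathcal H'=\mathcal H\vee\sigma(\xi)$ be histories with finite information. For every $s>0$,*

(2) $\qquad \mathcal H'\times B(s)\cong\mathcal H\times B\big(s+i(\mathcal H')-i(\mathcal H)\big)\quad\text{over }\mathcal H.$

*If $G$ is nonamenable, then for every $s>0$,*

(3) $\qquad (\mathcal Z\vee\sigma(\xi))\times B(s)\cong\mathcal Z\times B(s+h)\quad\text{over }\mathcal Z.$

To remove the outside noise, we divide the blocks into infinitely many layers and let each layer be run on noise discarded by the next. Define
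$$v_g=\sum_{u\in A_g}\operatorname{Var}\big(X_u\mid\mathcal Z,\ (\xi_{g'})_{g'\ne g}\big).$$

THEOREM 4. *Assume that $G$ is nonamenable, that $G$ acts freely on $\mathcal Z$, and that $Ev_e>0$. Then $\mathcal Z\vee\sigma(\xi)$ is a Bernoulli extension of $\mathcal Z$ with finite positive entropy.*

It remains to find a suitable $\mathcal Z$ inside $X$, and then to remove it with the help of the noise it has released. This gives the main result.

THEOREM 5. *Every nonconstant invariant determinantal field on a countably infinite group is isomorphic to $B(s)$ for some $0<s<\infty$.*

All five theorems are proved in the Appendix. If $G$ is sofic, the number $s$ is an isomorphism invariant and equals the sofic entropy; see Bowen (2010). Two such fields are then isomorphic exactly when their entropies agree. For nonamenable sofic $G$, (3) with trivial $\mathcal Z$ and $A_g=\{g\}\times[k]$ gives $s=h$, in agreement with the formula of Mészáros (2020).

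**4. Examples.** We give three examples. The first explains why blocks are needed, and the other two are standard families covered by Theorem 5.

EXAMPLE 1. Let $N$ be a nontrivial finite subgroup, let $k=1$, and let $Q$ project onto the functions that are constant on each coset $gN$. The field chooses one uniform point in each coset, and $h=|N|^{-1}\log|N|$. Every bit is determined by the others, so $v_g=0$ if all single sites are taken as blocks. A block that contains a whole coset has positive conditional variance.

EXAMPLE 2. Let $L$ be the adjacency operator of a Cayley graph of $G$, and let $Q=f(L)$ for a Borel function $f$ with values in $[0,1]$. The choice $f(x)=(1+e^{\beta(x-\mu)})^{-1}$ gives the occupation numbers of free fermions at inverse temperature $\beta$. The indicator of $(-\infty,\mu]$ gives the ground state. All these fields are Bernoulli unless they are constant, also on regular trees and on groups with Kazhdan's property.

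EXAMPLE 3. Let $G$ act freely on the cells of a complex, with $k$ orbits in a given dimension. Orient these cells equivariantly. The projections onto the closed spaces of $\ell^2$ cycles, boundaries, cocycles or coboundaries are equivariant kernels. They give random complexes of the kind that Lyons (2009) relates to $\ell^2$-Betti numbers. Theorem 5 applies in every dimension.

**5. Concluding remarks.** Determinantal structure enters the proof through closure under conditioning, tail triviality, two probability bounds, and one stability estimate. The estimate says that changing an external field on a set of small density changes the other marginals by at most that density on average. No spatial decay is needed.

The isomorphism is only measurable, and we do not claim that it is finitary. It commutes with $G$, but not necessarily with other symmetries of the kernel. We have not treated non-Hermitian kernels or general strongly Rayleigh measures.

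## APPENDIX: PROOFS

We use the following facts.

(F1) Determinantal laws are closed under restriction, conditioning on finitely many bits, and weak limits. They are negatively associated and have trivial tail; see Lyons (2003). By martingale convergence they are also closed under conditioning on any set of bits.

(F2) For each $a>0$ there are $c,c'>0$ such that $P(|f-Ef|\ge an)\le c'e^{-cn}$ for every determinantal law on $n$ bits and every $f$ that is 1-Lipschitz in Hamming distance; see Pemantle and Peres (2014).

(F3) For a determinantal law on a finite set, every configuration has probability at most $\exp(-\frac12\sum_u\operatorname{Var}X_u)$. Indeed, the probability is $|\det(K-P_0)|$, where $P_0$ projects onto the zeros of the configuration. Row $u$ has squared norm at most $\max(K_{uu},1-K_{uu})\le1-\operatorname{Var}X_u$, and Hadamard's inequality applies.

(F4) If $\mathcal A$ is free and ergodic, there is an automorphism $\tau\omega=\gamma(\omega)^{-1}\omega$, with $\gamma$ an $\mathcal A$-measurable element of $G$, that acts on $\mathcal A$ as a copy of an irrational rotation. This is Theorem 3.5 in Kechris (2010) combined with Dye's theorem. Its orbits divide $G$, equivariantly and $\mathcal A$-measurably, into ordered copies of $\mathbb Z$, which we call *lines*. Adding a field that has trivial tail given $\mathcal A$ preserves ergodicity, both of $G$ and of $\tau$, since conditional covariances of local functions tend to zero with the distance.

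(F5) Let $(H_n,Y_n)_{n\in\mathbb Z}$ be a finite-valued ergodic process in which the $Y_n$ are independent given the whole of $H$. Then $(H,Y)$ generates the same $\sigma$-field as $(H,\eta)$ for a finite-valued i.i.d. process $\eta$ that is a factor of $(H,Y)$, is independent of $H$, and has entropy $H(Y_0\mid H)$. This is a special case of the relative isomorphism theory of Thouvenot (1975); see also Kieffer (1984).

By (F1) and (F4), all systems below are ergodic.

PROOF OF THEOREM 1. The conditional laws of the earlier $U_{g'}$ involve only $\mathcal B$ and blocks earlier than $g$. Hence, given $\mathcal B$ and all earlier pairs $(\xi_{g'},U_{g'})$, the block $\xi_g$ has law $p_g$ and $U_g$ has law $\lambda$. Sorting a finite subset of $G$ by its labels shows that $U$ is i.i.d. given $\mathcal B$. The rest of (a) holds by construction.

In (b), reading $Y_g$ replaces $E_g$ by $E_g\cap f_g^{-1}(Y_g)$ and preserves conditional independence. This also gives the entropy identity.

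The factor $\mathcal H$ is free, since it contains $C$. Take $\tau$ from (F4). A rotation has a finite generator, so (F5) applies to the process $Y_e\circ\tau^n$ over $\mathcal H$. Let $\eta_e$ be the resulting variable, and extend it equivariantly to a field $\eta$.

Given $\mathcal H$, the values of $\eta$ on a line are i.i.d. with a fixed law. They are a function of the values of $Y$ on that line, and they determine those values. Distinct lines are independent given $\mathcal H$. Thus $\eta$ is i.i.d., is independent of $\mathcal H$, and generates $\mathcal H'$ together with $\mathcal H$. $\square$

PROOF OF THEOREM 2. *Step 1: external fields.* Fix a value of $\nu$ and a kernel $K$ for it. For a bounded real function $\eta$ on the sites, set
$$M=e^{\eta/2}K^{1/2},\qquad K^\eta=M(1-K+M^*M)^{-1}M^*.$$
This is a positive contraction. Suppose first that $\eta$ has finite support. The identity $E\prod z_u^{X_u}=\det(1+(z-1)K)$ shows that $K^\eta$ is a kernel for $\nu$ reweighted by $\exp\sum\eta_uX_u$.

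The inverted operator is at least $\min(1,\inf e^\eta)$. Hence $K^\eta$ is strongly continuous under bounded pointwise convergence of $\eta$. The law $\nu^\eta$ with kernel $K^\eta$ therefore depends only on $\nu$ and $\eta$. It is continuous in $\eta$ on each cube $\{|\eta|\le L\}$ with the product topology.

Let $\mu_u(\eta)$ and $c_{uw}(\eta)$ be the means and covariances under $\nu^\eta$. For $u\ne w$ we have $c_{uw}=-|K^\eta_{uw}|^2$. Since $(K^\eta)^2\le K^\eta$,
$$\sum_uc_{uw}\ge0,\qquad\sum_u|c_{uw}|\le\tfrac12.$$
With $\zeta=\eta'-\eta$,

(4) $\qquad \displaystyle\mu_u(\eta')-\mu_u(\eta)=\int_0^1\sum_wc_{uw}(\eta+\theta\zeta)\,\zeta_w\,d\theta.$

For finite supports this is differentiation of an exponential family. The general case follows by strong continuity.

*Step 2: stability.* Let $\eta\le\eta'$ be bounded equivariant random fields that differ on a set of sites $\Delta$. Write $\langle f\rangle=E\sum_{u\in A_e}f_u$. By invariance, we may interchange the roles of $u$ and $w$ when averaging (4). This gives
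$$\langle\mu(\eta')-\mu(\eta)\rangle=\int_0^1\Big\langle\zeta_w\sum_uc_{uw}\Big\rangle\,d\theta\ge0.$$
Outside $\Delta$ the means decrease, by (4). On $\Delta$ they increase by at most one. Hence
$$\big\langle(\mu(\eta)-\mu(\eta'))1_{\Delta^c}\big\rangle\le\langle1_\Delta\rangle.$$

Consider a block disjoint from $\Delta$. By negative association and continuity, its law under $\nu^{\eta'}$ is stochastically dominated by its law under $\nu^\eta$. A monotone coupling bounds the $\ell^1$ distance between the two laws by twice the total decrease of the means in the block.

Fix $L>0$. For a configuration $x$, let $\eta^t(x)$ equal $L(2x_u-1)$ on the blocks with label below $t$, and zero elsewhere. Let $q^t_g(x)$ be the law of block $g$ under $\nu^{\eta^t(x)}$. For equivariant random configurations $x,x'$, compare each with their pointwise maximum. The preceding bounds give

(5) $\qquad E\big[\|q_e^t(x)-q_e^t(x')\|;\,T_e\ge t\big]\le2m\,P(T_e<t,\ x\ne x'\text{ on }A_e).$

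The constant does not depend on $L$.

*Step 3: two approximations.* Let $p_e^t$ be the law of $\xi_e$ given $\mathcal Z$, the truncated labels $(T_g\wedge t)_g$, and the blocks with label below $t$. Obtain $O$ from $\xi$ by flipping each bit independently with probability $1/(1+e^L)$.

By Bayes' formula, martingale convergence and Step 1, $q_e^t(O)$ is the conditional expectation of $p_e^t$ when those blocks are observed through $O$. Now $p_e^t$ is approximated in $L^2$ by functions that involve finitely many blocks, and on these $O=\xi$ with probability tending to one as $L\to\infty$. Conditional expectation is the best $L^2$ approximation, so $q^t_e(O)\to p^t_e$. Together with (5), this gives

(6) $\qquad E\big[\|q_e^t(\xi)-p_e^t\|;\,T_e\ge t\big]\to0\quad\text{as }L\to\infty.$

Define $q_g^{t,W}$ like $q^t_g$, but with the external field set to zero outside the blocks indexed by $gW$. For fixed $L$, uniform continuity on the compact cube gives

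(7) $\qquad E\sup_x\|q_e^{t,W}(x)-q_e^t(x)\|\to0\quad\text{as }W\uparrow G.$

*Step 4: propagation of errors.* Let $\xi'$ be the local run with $q_g=q_g^{T_g,W}(\xi')$, and put $d(t)=P(T_e<t,\ \xi'_e\ne\xi_e)$. Let $\varepsilon(t)$ be the sum of the left sides of (6) and (7).

The proposals $U_e$ are independent of everything earlier, so (1) applies. On $\{T_e\ge t\}$, the vectors $q_e^{t,W}(\xi')$ and $p_e^t$ do not involve the value of $T_e$. Therefore
$$d(t)\le3\int_0^tE\big[\|q_e^{t',W}(\xi')-p_e^{t'}\|;\,T_e\ge t'\big]\frac{dt'}{1-t'}\le3\int_0^t\frac{2m\,d(t')+\varepsilon(t')}{1-t'}\,dt'.$$
By Gronwall's inequality, for $0<\delta<1$,
$$P(\xi'_e\ne\xi_e)\le\delta+\frac3\delta\,e^{6m/\delta}\int_0^1\varepsilon(t)\,dt.$$
Choose first $\delta$, then $L$, and then $W$. By bounded convergence the right side can be made arbitrarily small. $\square$

PROOF OF THEOREM 3. By Theorem 2 and Fano's inequality, we may pass to a subsequence with $\sum_nH(\xi_e^n\mid\xi_e)<s$.

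Start from $\mathcal H$ and read $\xi^1$ in order of increasing depth. Each depth is a step of the form in Theorem 1(b). Each set $E_g$ changes only once, so the union of these steps is again a history. Continue with $\xi^2,\xi^3,\dots$. The final factor
$$\mathcal W=\mathcal H\vee\sigma(\xi^1,\xi^2,\dots)$$
is a Bernoulli extension of $\mathcal H$. Call its entropy $s_1$. It contains $\xi$, since $\xi^n\to\xi$.

Now perform the same readings starting from $\mathcal H'$. They end in the same $\mathcal W$, which is therefore also a Bernoulli extension of $\mathcal H'$. Since $\xi$ is now known, its entropy satisfies
$$s_2\le\sum_nH(\xi_e^n\mid\xi_e)<s.$$

The sets $E_e$ decrease in both readings, and those of the second are contained in those of the first. The information in the second reading is bounded, so both limit sets have positive measure. By martingale convergence, the law of $U_e$ given $\mathcal W$ is $\lambda$ conditioned on either limit set. The two sets therefore have the same measure, and
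$$i(\mathcal H)+s_1=i(\mathcal H')+s_2.$$
Multiplying $\mathcal H'\times B(s_2)\cong\mathcal W\cong\mathcal H\times B(s_1)$ by $B(s-s_2)$ proves (2).

For (3), write $B(s)=C\times B(s/2)$, obtain the labels from $C$, and apply (2) with $\mathcal H=\mathcal B$. $\square$

PROOF OF THEOREM 4. The factor $\mathcal Z$ is nonatomic. We may therefore partition $G$, equivariantly and $\mathcal Z$-measurably, into layers $I_1,I_2,\dots$ with
$$\bar v_n=E[v_e;\,e\in I_n]>0.$$
Let $\mathcal Z_n$ be generated by $\mathcal Z_0=\mathcal Z$ and the blocks in the first $n$ layers. By (F1), layer $n$ is a determinantal extension of $\mathcal Z_{n-1}$. Choose $0<\alpha_{n-1}<1/2$ with
$$\sqrt{\alpha_{n-1}}+\sqrt{1-\alpha_{n-1}}\le e^{\bar v_n/16}.$$
Write $H(\alpha)$ for the binary entropy.

*Claim.* For all $s,\varepsilon>0$, the system $\mathcal Z_n\times B(s)$ is generated by $\mathcal Z_{n-1}$ and two i.i.d. fields $R$ and $N$ with the following properties:

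- $\mathcal Z_{n-1}$, $R$ and $N$ are independent.
- $R$ consists of bits with mean $\alpha_{n-1}$.
- $R_e$ agrees with a $\mathcal Z_n$-measurable bit except with probability at most $\varepsilon$.
- $(R,N)$ has entropy $s+h_n$, where $h_n\le m\log 2\cdot P(e\in I_n)$.

It is essential that $\alpha_{n-1}$ does not depend on $\varepsilon$.

*Proof of the claim.* Write $\alpha=\alpha_{n-1}$. We may assume that $\varepsilon<1/2$ and $H(\varepsilon)<s/2$. Take lines from (F4) for $\mathcal Z$. By Rokhlin's lemma, cut them $\mathcal Z$-measurably into intervals of length $r$, apart from a set of density at most $1/r$ whose points form intervals of length one.

For each interval $\rho$, merge the blocks indexed by $\rho\cap I_n$ into one block, attached to the first point of $\rho$. Denote its contents by $\xi_\rho\in\{0,1\}^{rm}$. Let $\pi_\rho$ be their law given $\mathcal Z$ and all bits outside this block. From now on $\rho$ is the interval containing $e$.

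We first show that

(8) $\qquad \displaystyle r^{-1}\sum_{g\in\rho\cap I_n}v_g\to\bar v_n\quad\text{in }L^1\text{ as }r\to\infty.$

By (F4) and the ergodic theorem, averages of $v_g1\{g\in I_n\}$ over $j$ consecutive points converge to $\bar v_n$ in $L^1$. Averaging these moving averages over an interval of length $r$ gives the left side of (8), up to $O(jm/r)$. By invariance, this averaging does not increase their expected error. Let $r\to\infty$ and then $j\to\infty$.

By the law of total variance, the sum of the variances under $\pi_\rho$ is at least the conditional expectation of $\sum_{g\in\rho\cap I_n}v_g$. By (8) and (F3), with probability tending to one, every atom of $\pi_\rho$ is at most $e^{-r\bar v_n/4}$.

Let $\beta$ be the law of $r$ independent bits with mean $\alpha$. Choose $\varphi:\{0,1\}^{rm}\to\{0,1\}^r$ at random, with independent values of law $\beta$. If all atoms of $\pi$ are at most $a$, then $\varphi_*\pi(y)$ has mean $\beta(y)$ and variance at most $a\beta(y)$. Hence
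$$E_\varphi\|\varphi_*\pi-\beta\|\le\sqrt a\,\big(\sqrt\alpha+\sqrt{1-\alpha}\big)^r.$$
For $a=e^{-r\bar v_n/4}$ the right side is at most $e^{-r\bar v_n/16}$. We can thus fix a large $r$ and a deterministic $\varphi$ such that
$$E\|\varphi_*\pi_\rho-\beta\|+1/r\le\varepsilon.$$

Write $B(s)=C\times B(s/2)$. Run the sampler of Section 2 over $\mathcal Z_{n-1}$, with the merged blocks and this $\varphi$. Let $h_n$ be the corresponding value of $h$. It is at most $\log 2$ times the expected size of the block at $e$, which gives the stated bound.

The conditional law $p_\rho$ used by the sampler is a conditional expectation of $\pi_\rho$. By convexity, $E\|\varphi_*p_\rho-\beta\|\le E\|\varphi_*\pi_\rho-\beta\|$.

For each interval, apply the first proposal sequence of its block to $\beta$ in place of $\varphi_*p_\rho$. Write the output bits along the interval, using only the first bit on an interval of length one. This defines a field $R$ of independent bits with mean $\alpha$, independent of $\mathcal B$. The same proposals produce $\varphi(\xi_\rho)$, so $R_e$ differs from the corresponding bit of $\varphi(\xi_\rho)$ with probability at most $\varepsilon$. That bit is $\mathcal Z_n$-measurable.

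Put $\mathcal A=\mathcal Z_n\vee\sigma(C)$. By Theorem 1(b), $\mathcal A\vee\sigma(R)$ is a history and a Bernoulli extension of $\mathcal A$. By subadditivity and invariance, its entropy $s_0$ is at most $H(R_e\mid\mathcal A)\le H(\varepsilon)<s/2$. Also $\mathcal B\vee\sigma(R)$ is a history, with information $H(\alpha)$. Using (2),
$$\mathcal A\times B(s/2)\cong(\mathcal A\vee\sigma(R))\times B(s/2-s_0)\cong(\mathcal B\vee\sigma(R))\times B\big(s/2+h_n-H(\alpha)\big).$$
The first isomorphism is over $\mathcal A$ and the second is over $\mathcal B\vee\sigma(R)$. Let $N$ consist of $C$ and the last factor. This proves the claim.

We now apply the claim for $n=1,2,\dots$. At level $n$, take for $B(s)$ a field $R^n$ of independent bits with mean $\alpha_n$, and call the outputs $R^{n-1}$ and $N^n$. Level $n$ gives a factor map
$$\mathcal Z_n\times R^n\to\mathcal Z_{n-1}\times R^{n-1}.$$
Thus $R^0,\dots,R^n$ are functions of $\mathcal Z_n$ and $R^n$. Choose a nonempty finite $W_n\subset G$ such that each $R^j_e$, $j\le n$, agrees with a function of $\mathcal Z_n$ and $(R^n_g)_{g\in W_n}$ except with probability $1/n$. Then construct level $n+1$ with $\varepsilon=1/(n|W_n|)$.

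Pass to the inverse limit of these systems. It contains $\mathcal Z\vee\sigma(\xi)$ and all the $R^n$. For every $n$,
$$\mathcal Z_n\vee\sigma(R^n)=\mathcal Z\vee\sigma(R^0,N^1,\dots,N^n),$$
and the factors on the right are independent. The inverse limit is therefore a Bernoulli extension of $\mathcal Z$. Its entropy is at least $H(\alpha_0)>0$ and at most $\sum_nh_n+\log2<\infty$.

For $n\ge j$, the bit $R^j_e$ agrees with a $\mathcal Z_{n+1}$-measurable bit except with probability $2/n$. Letting $n\to\infty$ shows that every $R^j$ is measurable with respect to $\mathcal Z\vee\sigma(\xi)$. Hence the inverse limit equals this factor. $\square$

PROOF OF THEOREM 5. After relabeling $[k]$, we may assume that $p=P(X_{(e,1)}=1)$ lies in $(0,1)$. Put $\kappa=p(1-p)$.

By tail triviality there is a finite $\Lambda\ni e$ in $G$ such that
$$v=\sum_{u\in\Lambda\times[k]}\operatorname{Var}\big(X_u\mid\text{bits outside }\Lambda\times[k]\big)$$
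has $Ev>0$. Call $g\Lambda\times[k]$ the *window* at $g$, and let $\ell=k|\Lambda|$.

*Step 1: markers.* Let $D\supset\Lambda$ be a large finite symmetric subset of $G$, and set $F=D^3\setminus\Lambda$. A pattern $P\in\{0,1\}^F$ *occurs* at $g$ if $X_{(gf,1)}=P_f$ for all $f\in F$. Call $P$ *good* if, for every $g\ne e$ with $g\Lambda\cap D^3\ne\emptyset$, there is $f\in F\cap gF$ with $P_f\ne P_{g^{-1}f}$.

There are at most $|D|^4$ such $g$. Each has the form $d_1d_2d_3d_4^{-1}$ with $d_i\in D$, and then $d_1d_2D\subset D^3\cap gD^3$. So there are at least $(|D|-2|\Lambda|)/3$ disjoint pairs $\{f,g^{-1}f\}$ in $F$.

By negative correlation, the two bits of $X$ in a pair differ with probability at least $2\kappa$. By (F2), the probability that they agree in all pairs is exponentially small in $|D|$. Hence the pattern occurring at $e$ is good with probability tending to one as $|D|\to\infty$. For large $D$, fix a good $P$ whose set $I$ of occurrences satisfies $E[v;\,e\in I]>0$. By (F3),

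(9) $\qquad P(e\in I)\le e^{-\kappa|F|/2}.$

In any configuration, distinct occurrences $g,g'$ satisfy $g'\Lambda\cap gD^3=\emptyset$. The windows at $I$ are therefore disjoint, and changing their contents destroys no occurrence. It creates none either, because the pattern of a new occurrence would meet the window of a surviving one. Thus $I$ is unchanged by such changes.

The configuration with these windows blanked out generates a free factor when $D$ is large. To see this, fix $\gamma\ne e$. For each $g$, consider the event that $(g,1)$ and $(\gamma g,1)$ lie outside the windows and carry different bits. Its probability is at least $2\kappa-2|\Lambda|P(e\in I)$, which is positive by (9). The event depends on finitely many sites, which leave every finite set as $g$ does. By Fatou's lemma and tail triviality, it occurs for infinitely many $g$ almost surely. Hence $\gamma$ almost surely does not fix the blanked configuration.

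In particular, $X$ is free. Theorem 2, with trivial $\mathcal Z$ and $C=T$, shows that $X$ is a factor of i.i.d. If $G$ is amenable, the theorem now follows from Ornstein and Weiss (1987). Assume from now on that $G$ is nonamenable.

*Step 2: discarding the marked windows.* Let $G_n\uparrow G$ be finite sets. Let $\mathcal G'_n$ be generated by $I$ and the bits outside the windows at $I\cap G_n$, and put $\mathcal G'=\bigcap_n\mathcal G'_n$. This does not depend on the choice of the $G_n$, so it is a factor. It is free by Step 1.

Each event $\{I\cap G_n=A\}$ is determined by the bits outside the windows at $A$, and on this event those bits determine $I$. Conditioning on $\mathcal G'_n$ is therefore ordinary conditioning on a set of bits. By (F1) and reverse martingale convergence, the windows at $I$ form a determinantal extension of $\mathcal G'$. Its variable $v_e$ equals $v1\{e\in I\}$. Theorem 4 gives

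(10) $\qquad X\cong\mathcal G'\times B(2\delta)\quad\text{for some }0<\delta<\infty.$

*Step 3: windows chosen by the discarded noise.* Let $C'$ be a copy of $B(\delta)$ independent of $X$. Choose, as a factor of $C'$, a set $S\subset G$ that is maximal subject to $g^{-1}g'\notin D^{12}$ for distinct $g,g'\in S$; see Kechris, Solecki and Todorcevic (1999). Then $P(e\in S)\ge|D|^{-12}$.

Let $J$ consist of those $g\in S$ for which no choice of contents in the window at $g$ gives an occurrence of $P$ at a point of $gD^8$. By (F3),

(11) $\qquad P(e\notin J\mid e\in S)\le|D|^8e^{-\kappa(|F|-|\Lambda|)/2}.$

We check three invariance properties.

(i) $J$ does not depend on the contents of the windows at $S$. The condition at $g$ involves only $gD^{11}$, which meets no other such window, and it ignores the contents of the window at $g$.

(ii) $I$ does not depend on the contents of the windows at $J$. An occurrence whose pattern meets the window at $g\in J$ lies in $gD^4$, and its pattern meets no other window at $S$. It is excluded by the definition of $J$.

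(iii) $J$ does not depend on the contents of the windows at $I$. Let $g\in J$. No window at $I$ meets $gD^7$, and in particular the windows at $I$ and $J$ are disjoint. Change the windows at $I$, and suppose that some contents of the window at $g$ then give an occurrence in $gD^8$. If its pattern misses this window, it belongs to $I$, since $I$ is unchanged. If its pattern meets this window, the pattern lies in $gD^7$, where nothing else was changed. Both cases contradict $g\in J$. Since the change can be reversed, $J$ is unchanged.

Define $\mathcal G''$ like $\mathcal G'$, but include $C'$, $I$ and $J$ and hide the windows at $(I\cup J)\cap G_n$. By (i)–(iii) and the argument of Step 2, the windows at $I\cup J$ form a determinantal extension of $\mathcal G''$. Let $\mathcal G''_I$ and $\mathcal G''_J$ be obtained by adding to $\mathcal G''$ the contents of the windows at $I$ and at $J$, respectively.

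Let $\mathcal Y$ be generated by $C'$ and the bits outside the windows at $S$. By (i), $J$ is $\mathcal Y$-measurable. Let $\mathcal Y'$ be obtained by adding the windows at $S\setminus J$. Then $\mathcal Y$ is a determinantal extension of $\sigma(C')$, and $\mathcal Y'$ is one of $\mathcal Y$. We claim that

(12) $\qquad \mathcal G''_J=\mathcal G'\vee\sigma(C'),\qquad\mathcal G''_I=\mathcal Y'.$

For the first identity, (iii) gives $\mathcal G''_J\subset\mathcal G'_n\vee\sigma(C')$ for all $n$. By independence of $C'$, the intersection of these $\sigma$-fields is $\mathcal G'\vee\sigma(C')$. Conversely, $\mathcal G'$ adds to $\mathcal G''_J$ only tail information about the windows at $I$. Given $\mathcal G''_J$, these windows are determinantal and have trivial tail by (F1).

For the second identity, clearly $\mathcal Y'\subset\mathcal G''_I$. By (ii), $\mathcal G''_I$ adds to $\mathcal Y'$ only tail information about the windows at $J$. Given $\mathcal Y'$, these too have trivial tail. This proves (12).

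*Step 4: the exchange.* By (3), there are constants $a$ and $b$ such that, for all $s>0$,
$$\mathcal G''_J\times B(s)\cong\mathcal G''\times B(s+a),\qquad\mathcal G''_I\times B(s)\cong\mathcal G''\times B(s+b).$$

The constant $a$ is the entropy of a window at $J$ given $\mathcal G''$ and the earlier windows. Conditioning on all other bits can only reduce it. The entropy of a bit is at least its variance, so a window given all other bits has entropy at least $v/\ell$. Hence
$$a\ge\ell^{-1}E[v;\,e\in J]\ge\ell^{-1}|D|^{-12}\big(Ev-\ell\,P(e\notin J\mid e\in S)\big).$$
On the other hand, $b\le\ell\,P(e\in I)$.

We have $|F|\ge|D|-|\Lambda|$. By (9) and (11), $a$ is bounded below by an inverse power of $|D|$, while $b$ is exponentially small. These bounds do not involve $\delta$, so we may choose $D$ in Step 1 so large that $a>b$.

Split $B(2\delta)$ in (10) as $C'\times B(\delta)$. By (12),
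$$X\cong\mathcal G''_J\times B(\delta)\cong\mathcal G''\times B(\delta+a)\cong\mathcal Y'\times B(\delta+a-b).$$
The last factor has positive entropy. Two further applications of (3), first to $\mathcal Y'$ over $\mathcal Y$ and then to $\mathcal Y$ over $\sigma(C')$, give $X\cong C'\times B(s')$ with $s'<\infty$. Thus $X\cong B(\delta+s')$. $\square$
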